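\documentclass[reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hp}{\mathbb H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\gconv}{\boxplus_\gamma}

\title[Positivity of high temperature convolutions]{Positivity of the
convolutions for multivariate Bessel functions and Jack polynomials in the
high temperature regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When the dimension $N$ tends to infinity and the multiplicity $k$ tends to zero
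with $kN\to\gamma>0$, the multiplication of Bessel functions of type $A_{N-1}$
turns into the $\gamma$-convolution. This operation on moment sequences
interpolates between classical and free convolution. It was introduced by
Benaych-Georges, Cuenca and Gorin and by Mergny and Potters, who left open
whether it sends probability measures to probability measures. We prove that it
does, for every $\gamma>0$. The proof is an induction on the degree by means of
divided differences, reminiscent of the diagonalization of the frozen covariance
matrices by Andraus and Voit. We also extend the convolution to arbitrary
distributions, prove a sharp Stam inequality for it, and establish positivity
for its discrete counterpart, which comes from products of Jack polynomials.
\end{abstract}

\maketitle

\section{Introduction}

For the multiplicities $k=1/2,1,2$, the Bessel functions $J_k^A$ of type
$A_{N-1}$ are Laplace transforms of orbits of real, complex and quaternionic
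Hermitian matrices. Adding two independent matrices gives a product formula
\begin{equation}\label{product}
J_k^A(x,\cdot)\,J_k^A(y,\cdot)=\int J_k^A(u,\cdot)\,d\mu_{x,y}(u)
\qquad(x,y\in\R^N)
\end{equation}
with probability measures $\mu_{x,y}$. It is conjectured that such measures
exist for all $k>0$; see \cite{Ro}, \cite{GM}. This is a continuous form of
Stanley's conjecture \cite{St} on the structure constants of Jack polynomials.

Two limits of \eqref{product} are deterministic. In the freezing regime, where
$N$ is fixed and $k\to\infty$, one obtains the finite free convolution of
polynomials \cite{GM}, \cite{MSS}. There the conjecture reduces to the
preservation of real zeros, which is a theorem of Walsh \cite{W}. In the high
temperature regime, where $N\to\infty$ and $kN\to\gamma\in\,]0,\infty[$, one
obtains the $\gamma$-convolution $\gconv$ of Benaych-Georges, Cuenca and Gorin
\cite{BCG} and Mergny and Potters \cite{MP}. It tends to classical convolution
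for $\gamma\to0$ and to free convolution for $\gamma\to\infty$. Its definition,
however, only assigns a sequence of real numbers to two probability measures
$\mu,\nu$. Whether this sequence always consists of the moments of a probability
measure was left open in \cite{BCG} and \cite{MP}. To our knowledge this has so
far been confirmed only for special measures.

In Section 2 we answer the question affirmatively for all $\gamma>0$ and all
$\mu,\nu$ with finite moments. In fact we construct a transition kernel from
$\mu$ to $\mu\gconv\nu$, and we use it to extend $\gconv$ continuously to all
probability measures on $\R$. Section 3 is devoted to these kernels. We
diagonalize them in the Gaussian case, and we prove a sharp inequality for a
Fisher information which lies between the classical and the free one. In
Section 4 we prove positivity for the quantized $\gamma$-convolution of Cuenca
and Do{\l}\k{e}ga \cite{CD} on the limits of bounded signatures. This is the high
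temperature consequence of Stanley's conjecture. The conjectures for finite $N$
are not settled here.

Our method has a parallel in the freezing regime. Andraus and Voit
\cite[Theorem 3.1]{AV} diagonalize the inverse covariance matrix of the frozen
Hermite ensemble by an induction on the degree of polynomials. Their point is
that the divided differences which occur, once summed over the particles, leave
an explicit leading term and a remainder of lower degree. Our induction concerns
the Hankel forms whose positivity is in question. After integration against
$\nu$, the divided differences leave one square and an average of forms of the
same kind and of lower degree. In these forms $\gamma$ is replaced by $\gamma+1$
and the two measures have changed places, so the induction runs over all
parameters at once.

The closest earlier results belong to geometric function theory. The proof of
the P\'olya--Schoenberg conjecture by Ruscheweyh and Sheil-Small \cite{RS}, and
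its extension to prestarlike functions by Suffridge \cite{Su} and Ruscheweyh
\cite{Ru}, can be read as positivity theorems for a multiplicative
$\gamma$-convolution on the unit circle. We have not seen this connection
recorded, and we describe it in Remark~\ref{rem-circle}. Our proofs do not depend
on these theorems. The results of Section 3 should be compared with the
inequalities of Stam \cite{Sm} in the classical case, Voiculescu \cite{Vo} in the
free case, and Garza-Vargas, Srivastava and Stier \cite{GSS} in the freezing
regime.

\section{Positivity of the $\gamma$-convolution for arbitrary distributions}

Let $\cM$ be the set of probability measures on $\R$ whose moments $m_n$ are all
finite. For $\gamma>0$ we work in the spaces of formal series
$\cF_\gamma:=z^{-\gamma}\R[[1/z]]$. Note that $\cF_{\gamma+1}\subset\cF_\gamma$.
To $\mu\in\cM$ we attach
\begin{equation}\label{def-f}
f_\mu(z)=f_{\gamma,\mu}(z):=\exp\Bigl(-\gamma\int\log(z-x)\,d\mu(x)\Bigr)
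=z^{-\gamma}\exp\Bigl(\gamma\sum_{n\ge1}\frac{m_n(\mu)}{n}\,z^{-n}\Bigr).
\end{equation}
Integrals of formal series are always taken coefficientwise. With the Pochhammer
symbol $(\gamma)_n$ we define a linear bijection
$B_\gamma:\cF_\gamma\to\R[[s]]$ and a commutative, associative product on
$\cF_\gamma$ by
\begin{equation}\label{def-B}
B_\gamma\Bigl(\sum_{n\ge0}c_nz^{-\gamma-n}\Bigr):=\sum_{n\ge0}\frac{c_n}{(\gamma)_n}s^n,
\qquad f*_\gamma g:=B_\gamma^{-1}(B_\gamma f\cdot B_\gamma g).
\end{equation}
The $\gamma$-cumulants $\kappa_n$ of $\mu$ are given by
$\log B_\gamma f_\mu=\sum_{n\ge1}\kappa_ns^n/n$, and the $\gamma$-convolution
adds them; see \cite{BCG}, \cite{MP}. The problem is therefore whether
$f_\mu*_\gamma f_\nu$ has the form $f_\rho$ with $\rho\in\cM$.

For compactly supported $\mu$, formula \eqref{def-f} defines a holomorphic
function without zeros on the upper half plane $\Hp$. It has the following
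well-known representation; see \cite{CR}, \cite{K}.

\begin{lemma}\label{dirichlet}
Let $\mu$ have compact support, and let $X_\mu$ be the mean of a Dirichlet
process with parameter measure $\gamma\mu$. Then $X_\mu$ is bounded, and
$f_\mu(z)=E\bigl((z-X_\mu)^{-\gamma}\bigr)$ for $z\in\Hp$. In particular,
$B_\gamma f_\mu(s)=E(e^{sX_\mu})$.
\end{lemma}

For $\gamma=kN$ and $\mu=\frac1N\sum_i\delta_{x_i}$, the last function equals
$J_k^A(x,(s,0,\ldots,0))$. This explains the relation with \eqref{product}.

For $a\in\R$ and $f\in\cF_\gamma$ we write
$$f^a(z):=f(z)/(z-a)\in\cF_{\gamma+1}.$$
Our main result is as follows.

\begin{theorem}\label{main}
Let $\gamma>0$ and $\mu,\nu\in\cM$.
\begin{enumerate}
\item[\rm(1)] For each $a\in\R$ there is a probability measure
$K_{\mu,\nu}(a,\cdot)\in\cM$ with
\begin{equation}\label{def-K}
\frac{f_\mu^a*_\gamma f_\nu}{f_\mu*_\gamma f_\nu}
=\sum_{n\ge0}z^{-n-1}\int x^n\,K_{\mu,\nu}(a,dx).
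\end{equation}
\item[\rm(2)] There is a probability measure $\rho\in\cM$ with
$f_\rho=f_\mu*_\gamma f_\nu$. Its moments are
$m_n(\rho)=\iint x^nK_{\mu,\nu}(a,dx)\,d\mu(a)$.
\end{enumerate}
If $\mu$ and $\nu$ have compact support, then all these measures are unique and
have compact support. In this case we write $\mu\gconv\nu:=\rho$.
\end{theorem}

By Lemma \ref{dirichlet}, the compactly supported case says that the sum of two
independent Dirichlet means with total mass $\gamma$ is again distributed as a
Dirichlet mean with total mass $\gamma$.

The proof needs two lemmas. The first one relates the parameters $\gamma$ and
$\gamma+1$. Put $\partial g:=-g'/\gamma$ for $g\in\cF_\gamma$. For
$u\in\cF_{\gamma+1}$ and $U:=B_{\gamma+1}u$, a check on monomials gives
\begin{equation}\label{rules}
B_\gamma u=\frac s\gamma\,U,\qquad B_{\gamma+1}(\partial g)=B_\gamma g,\qquad
B_\gamma(zu)=U+\frac s\gamma\,U'.
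\end{equation}
The first two rules show that $B_\gamma(g')=-sB_\gamma g$. Hence
\begin{equation}\label{commute}
(f*_\gamma g)'=f'*_\gamma g,\qquad
B_\gamma\bigl(g(\cdot-y)\bigr)=e^{sy}B_\gamma g\quad(y\in\R).
\end{equation}
Moreover, \eqref{def-f} implies
\begin{equation}\label{urn}
\partial f_\mu=\int f_\mu^a\,d\mu(a),\qquad
f_{\gamma,\mu}^a=f_{\gamma+1,\mu_a}\quad\text{with}\quad
\mu_a:=\frac{\gamma\mu+\delta_a}{\gamma+1}\in\cM .
\end{equation}
We now abbreviate $f:=f_\mu$ and $g:=f_\nu$, and for $a,b,c\in\R$ we put
\begin{equation}\label{notation}
\begin{aligned}
F&:=f*_\gamma g,& F_a&:=f^a*_\gamma g,\\
H_{a,b}&:=g^b*_{\gamma+1}f^a,&\qquad H_{a,b,c}&:=(g^b)^c*_{\gamma+1}f^a .
\end{aligned}
\end{equation}
All coefficients of these series are polynomials in $a,b,c$. The second line of
\eqref{notation} arises from the first one by the substitution
\begin{equation}\label{subst}
(\gamma,f,g,a)\longmapsto(\gamma+1,g^b,f^a,c).
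\end{equation}

\begin{lemma}\label{expansion}
For all $a\in\R$,
$$F_a=\int H_{a,b}\,d\nu(b),\qquad F=\int(z-a-b)\,H_{a,b}\,d\nu(b).$$
\end{lemma}

\begin{proof}
Let $u\in\cF_{\gamma+1}$, $U:=B_{\gamma+1}u$ and $G:=B_\gamma g$. By
\eqref{rules}, both sides of
\begin{equation}\label{step1}
u*_\gamma g=u*_{\gamma+1}\partial g
\end{equation}
are mapped to $sUG/\gamma$ by $B_\gamma$. Next, $B_\gamma(z\,\partial g-g)=sG'/\gamma$.
Thus $z\,\partial g-g$ lies in $\cF_{\gamma+1}$ and is mapped to $G'$ by
$B_{\gamma+1}$. It follows that
\begin{equation}\label{step2}
z\,(u*_\gamma g)-(zu)*_\gamma g=u*_{\gamma+1}(z\,\partial g-g),
\end{equation}
because $B_\gamma$ maps the left side to
$UG+\frac s\gamma(UG)'-(U+\frac s\gamma U')G=\frac s\gamma UG'$.
By \eqref{urn} we have $\partial g=\int g^b\,d\nu(b)$ and
$z\,\partial g-g=\int b\,g^b\,d\nu(b)$. We take $u=f^a$, so that $f=zu-au$. Then
\eqref{step1} and \eqref{step2} give the two claims.
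\end{proof}

For $u,v\in\cF_\gamma$ we consider the divided difference
$$[u,v](z,w):=\frac{u(z)v(w)-v(z)u(w)}{z-w}.$$
It is bilinear and antisymmetric in $u,v$, and symmetric in $z,w$. For $m<n$,
$$\frac{z^{-m}w^{-n}-z^{-n}w^{-m}}{z-w}=\sum_{i=m+1}^{n}z^{-i}w^{i-m-n-1}.$$
Hence $[u,v]$ belongs to $\cK_\gamma:=(zw)^{-\gamma-1}\R[[1/z,1/w]]$. We write
$u\otimes u$ for $u(z)u(w)$. The next identity is the induction step. It is
similar in spirit to the Christoffel--Darboux formula of Heilmann and Lieb
\cite{HL} for matching polynomials.

\begin{lemma}\label{recursion}
For all $a\in\R$,
\begin{equation}\label{rec}
[F,F_a]=F_a\otimes F_a+\frac12\iint(b-c)^2\,[H_{a,b},H_{a,b,c}]\,d\nu(b)\,d\nu(c).
\end{equation}
\end{lemma}

\begin{proof}
We have $[(z-a)F_a,F_a]=F_a\otimes F_a$. Lemma \ref{expansion} and antisymmetry
therefore yield
\begin{align*}
[F,F_a]&=F_a\otimes F_a-\iint b\,[H_{a,b},H_{a,c}]\,d\nu(b)\,d\nu(c)\\
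&=F_a\otimes F_a-\frac12\iint(b-c)\,[H_{a,b},H_{a,c}]\,d\nu(b)\,d\nu(c).
\end{align*}
Since $g^b-g^c=(b-c)(g^b)^c$, we also have
\begin{equation}\label{divided}
H_{a,b}-H_{a,c}=(b-c)\,H_{a,b,c}.
\end{equation}
Thus $[H_{a,b},H_{a,c}]=-(b-c)[H_{a,b},H_{a,b,c}]$, and \eqref{rec} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\Theta=\sum_{i,j\ge0}\theta_{ij}z^{-\gamma-1-i}w^{-\gamma-1-j}\in\cK_\gamma$
let $M_n^\gamma(\Theta):=(\theta_{ij})_{0\le i,j<n}$. If $\Theta$ lies in the
smaller space $\cK_{\gamma+1}$, then
\begin{equation}\label{block}
M_n^\gamma(\Theta)=\begin{pmatrix}0&0\\0&M_{n-1}^{\gamma+1}(\Theta)\end{pmatrix}.
\end{equation}
We claim that $M_n^\gamma([F,F_a])$ is positive semidefinite for all $\gamma>0$,
$\mu,\nu\in\cM$ and $a\in\R$, and we use induction on $n$. For $n=0$ the matrix
is empty. Let $n\ge1$. The first term in \eqref{rec} contributes a positive
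semidefinite matrix of rank one. By \eqref{urn}, the substitution \eqref{subst}
leads to the admissible data $(\gamma+1,\nu_b,\mu_a,c)$. The induction
hypothesis and \eqref{block} thus show that
$M_n^\gamma([H_{a,b},H_{a,b,c}])$ is positive semidefinite for all $b,c$. The
claim now follows from \eqref{rec}.

The series $F$ and $F_a$ start with $z^{-\gamma}$ and $z^{-\gamma-1}$
respectively. Hence $G_a:=F_a/F=\sum_{n\ge0}q_n(a)z^{-n-1}$, where the $q_n$ are
polynomials and $q_0=1$. We get
\begin{equation}\label{hankel}
\frac{[F,F_a](z,w)}{F(z)F(w)}=\frac{G_a(w)-G_a(z)}{z-w}
=\sum_{i,j\ge0}q_{i+j}(a)\,z^{-i-1}w^{-j-1}.
\end{equation}
Division by $F(z)F(w)$ replaces each of the matrices $M$ above by $LML^T$ with a
triangular matrix $L$. So all Hankel matrices $(q_{i+j}(a))_{0\le i,j<n}$ are
positive semidefinite, and Hamburger's theorem gives (1).

The Hankel matrices of the numbers $\int q_n\,d\mu$ are positive semidefinite as
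well. These numbers are thus the moments of some $\rho\in\cM$. By
\eqref{commute} and \eqref{urn},
$$\frac{\partial F}{F}=\int\frac{F_a}{F}\,d\mu(a)=\sum_{n\ge0}m_n(\rho)z^{-n-1}
=\frac{\partial f_\rho}{f_\rho}.$$
As $F$ and $f_\rho$ have the same leading term, they are equal. This proves (2).

Finally, let $\mu,\nu$ have compact support. For holomorphic functions $u$ on
$\Hp$ put
\begin{equation}\label{def-T}
Tu(z):=E\bigl(u(z-X_\nu)\bigr).
\end{equation}
By \eqref{commute} and Lemma \ref{dirichlet}, the series $F$ and $F_a$ are the
convergent expansions of $Tf$ and $T(f^a)$ at infinity. Therefore $G_a$ and
$\partial F/F$ converge for large $|z|$. The moments in (1) and (2) then grow at
most geometrically, which implies the last assertion.
\end{proof}

We now remove the moment conditions. Let $D_\mu$ be the distribution function of
$\mu$, and put
$$d(\tilde\mu,\mu):=\sup_{x\in\R}\bigl(D_{\tilde\mu}(x)-D_\mu(x)\bigr)\in[0,1].$$
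The following estimate and its corollary are analogous to results of Bercovici
and Voiculescu \cite{BV} for free convolution.

\begin{proposition}\label{contraction}
If $\mu,\tilde\mu,\nu$ have compact support, then
$$d(\tilde\mu\gconv\nu,\mu\gconv\nu)\le d(\tilde\mu,\mu).$$
\end{proposition}

\begin{proof}
Let $T$ be as in \eqref{def-T}, and let $f:=f_\mu$. By analytic continuation we
have, on all of $\Hp$,
$$Tf=f_{\mu\gconv\nu}\ne0,\qquad
\frac{T(f^a)(z)}{Tf(z)}=\int\frac{K_{\mu,\nu}(a,dx)}{z-x}.$$
Consider the linear map $\Lambda\varphi:=T(f\varphi)/Tf$, which fixes constants.
For
$$\varphi_a(z):=\frac{1+az}{a-z}=-a-\frac{1+a^2}{z-a}\qquad(a\in\R)$$
we obtain $\operatorname{Im}\Lambda\varphi_a\ge0$. Letting $a\to\infty$ gives the
same for $\varphi_\infty(z):=z$. By Nevanlinna's representation, each holomorphic
$\varphi$ on $\Hp$ with $\operatorname{Im}\varphi\ge0$ is a real constant plus an
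integral of the $\varphi_a$ against a finite positive measure on
$\R\cup\{\infty\}$. Thus $\operatorname{Im}\varphi\ge0$ implies
$\operatorname{Im}\Lambda\varphi\ge0$. Applying this to rotations of $\varphi$,
we see that if $\varphi$ takes values in a closed convex sector with vertex $0$,
then so does $\Lambda\varphi$.

Now put $\varepsilon:=d(\tilde\mu,\mu)$, choose an integer $n>2\gamma$, and set
$\mu_j:=\mu+\frac jn(\tilde\mu-\mu)$ and $\rho_j:=\mu_j\gconv\nu$ for
$0\le j\le n$. By \eqref{def-f}, the function
$\operatorname{Im}\log(f_{\mu_{j+1}}/f_{\mu_j})$ is the Poisson integral of
$\gamma\pi(D_{\mu_{j+1}}-D_{\mu_j})$. Its values therefore lie in the interval
$[-\gamma\pi/n,\gamma\pi\varepsilon/n]$, whose length is less than $\pi$. We apply
the first part of the proof to $\mu_j$ and $\varphi=f_{\mu_{j+1}}/f_{\mu_j}$.
Since $\operatorname{Im}\log(f_{\rho_{j+1}}/f_{\rho_j})$ is continuous on $\Hp$
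and vanishes at infinity, it takes values in the same interval. Passing to
boundary values, we get $D_{\rho_{j+1}}-D_{\rho_j}\le\varepsilon/n$ almost
everywhere, and then everywhere by right continuity. Summation over $j$ completes
the proof.
\end{proof}

\begin{corollary}\label{general}
The operation $\gconv$ has a unique weakly continuous extension to all pairs of
probability measures on $\R$. This extension is commutative and associative, and
the L\'evy distance $d_L$ satisfies
\begin{equation}\label{levy}
d_L(\tilde\mu\gconv\tilde\nu,\mu\gconv\nu)\le d_L(\tilde\mu,\mu)+d_L(\tilde\nu,\nu).
\end{equation}
If $\mu$ and $\nu$ are supported in compact intervals $I$ and $J$, then
$\mu\gconv\nu$ is supported in $I+J$. If $\mu,\nu\in\cM$, then
$\mu\gconv\nu\in\cM$ and $f_{\mu\gconv\nu}=f_\mu*_\gamma f_\nu$.
\end{corollary}

\begin{proof}
By \eqref{commute}, translating one factor translates $\mu\gconv\nu$ by the same
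amount. For compactly supported measures, Proposition \ref{contraction} therefore
gives \eqref{levy}. These measures are dense, and the L\'evy metric is complete.
This yields the extension and its algebraic properties. The assertion on supports
follows from Proposition \ref{contraction} by comparison with
$\delta_x\gconv\delta_y=\delta_{x+y}$ for the endpoints $x,y$ of $I,J$.

Let $\mu^R$ be the image of $\mu$ under the projection of $\R$ onto $[-R,R]$.
For compactly supported $\mu,\nu$, a comparison with $\mu^R\gconv\nu^R$ shows that
$$(\mu\gconv\nu)(\{|x|>2R\})\le\mu(\{|x|>R\})+\nu(\{|x|>R\}).$$
For $\mu,\nu\in\cM$, all polynomials are hence uniformly integrable with respect
to the measures $\mu^R\gconv\nu^R$, $R>0$. The last assertion follows for
$R\to\infty$.
\end{proof}

\begin{remark}\label{rem-circle}
For a probability measure $\mu$ on the unit circle, the function
$z\exp(-\gamma\int\log(1-xz)\,d\mu(x))$ is starlike of order $1-\gamma/2$. By
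\cite{RS} for $\gamma=1,2$, and by \cite{Su}, \cite{Ru} in general, these
functions are closed under the coefficientwise product which is normalized to
have the unit $z(1-z)^{-\gamma}$. Concentrating both measures near $1$ offers
another route to part (2) of Theorem \ref{main}. The sector property in the proof
of Proposition \ref{contraction} also has a counterpart in \cite{RS}. The
advantage of \eqref{rec} is that it is an exact identity with positive terms. We
exploit this in the next section.
\end{remark}

\section{The transition kernels and the Stam inequality}

For a polynomial $\varphi$ we put
$K_{\mu,\nu}\varphi(a):=\int\varphi(x)\,K_{\mu,\nu}(a,dx)$. This is a polynomial
in $a$, and it is determined by \eqref{def-K}. It plays the role of the
conditional expectation of $\varphi(X+Y)$ given $X=a$; the kernels for free
convolution are due to Biane \cite{B}.

We first treat the Gaussian laws. For $t>0$ define monic polynomials by
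\begin{equation}\label{hermite}
p^{(t)}_{n+1}(x)=x\,p^{(t)}_n(x)-t(\gamma+n)\,p^{(t)}_{n-1}(x),\qquad
p^{(t)}_0=1,\quad p^{(t)}_{-1}=0.
\end{equation}
These are associated Hermite polynomials \cite{AW}. Their orthogonality measure
$\omega_t\in\cM$ is the high temperature limit of the Hermite ensembles
\cite{ABG}, and $\int(p_n^{(t)})^2\,d\omega_t=t^n(\gamma+1)_n$.

\begin{proposition}\label{gauss}
We have $B_\gamma f_{\omega_t}(s)=e^{ts^2/2}$. For $0<r<t$,
$$K_{\omega_r,\omega_{t-r}}\,p_n^{(t)}=p_n^{(r)}\qquad(n\ge0).$$
In particular, this operator from $L^2(\omega_t)$ to $L^2(\omega_r)$ has the
singular values $(r/t)^{n/2}$, $n\ge0$.
\end{proposition}

\begin{proof}
For $n\ge-1$ put
$u_n^{(t)}:=B_\gamma^{-1}\bigl(s^{n+1}e^{ts^2/2}/(\gamma)_{n+1}\bigr)$. This
series starts with $z^{-\gamma-n-1}$. By \eqref{rules},
$$z\,u_n^{(t)}=u_{n-1}^{(t)}+t(\gamma+n+1)\,u_{n+1}^{(t)}\qquad(n\ge0).$$
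Together with \eqref{hermite} this gives, by telescoping,
\begin{equation}\label{second-kind}
\frac{u_{-1}^{(t)}(z)}{z-x}=\sum_{n\ge0}p_n^{(t)}(x)\,u_n^{(t)}(z).
\end{equation}
We integrate against $\omega_t$ and use $u_0^{(t)}=\partial u_{-1}^{(t)}$. This
shows that $u_{-1}^{(t)}$ and $f_{\omega_t}$ have the same logarithmic
derivative, so they are equal.

Now take $\mu=\omega_r$ and $\nu=\omega_{t-r}$ in \eqref{notation}. Then
$F=u_{-1}^{(t)}$ and $u_n^{(r)}*_\gamma g=u_n^{(t)}$. Formula \eqref{second-kind}
for the parameter $r$ yields $F_a=\sum_np_n^{(r)}(a)\,u_n^{(t)}$. Integrating
\eqref{second-kind} for the parameter $t$ against $K_{\mu,\nu}(a,dx)$ yields
$F_a=\sum_nK_{\mu,\nu}p_n^{(t)}(a)\,u_n^{(t)}$. The claim follows by comparison.
\end{proof}

\begin{remark}
The formal substitution $\gamma=-N$ leads back to the freezing regime. For an
empirical measure $\mu$ of $N$ points, $f_\mu$ becomes the monic polynomial with
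these zeros, and $*_\gamma$ becomes the finite free convolution. For $t=-1/2$,
\eqref{hermite} becomes the Hermite recurrence in reversed order. It then defines
the orthogonal polynomials of the empirical measure of the zeros of the $N$-th
Hermite polynomial, which give the eigenvectors in \cite[Theorem 3.1]{AV}.
\end{remark}

For general measures we have the following bound. By Proposition \ref{gauss}, or
by taking $\varphi$ linear, its constant is optimal.

\begin{theorem}\label{variance}
Let $\mu,\nu\in\cM$ and $\rho:=\mu\gconv\nu$. For all polynomials $\varphi$ with
$\int\varphi\,d\rho=0$,
$$\int(K_{\mu,\nu}\varphi)^2\,d\mu+\int(K_{\nu,\mu}\varphi)^2\,d\nu
\le\int\varphi^2\,d\rho.$$
\end{theorem}

\begin{proof}
For elements of $\cK_\gamma$ write $\Theta\succeq\tilde\Theta$ if all matrices
$M_n^\gamma(\Theta-\tilde\Theta)$ are positive semidefinite. The proof of Theorem
\ref{main} shows that $[F,F_a]\succeq F_a\otimes F_a$. After the substitution
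\eqref{subst} this reads
$[H_{a,b},H_{a,b,c}]\succeq H_{a,b,c}\otimes H_{a,b,c}$. We insert this into
\eqref{rec} and use \eqref{divided} and Lemma \ref{expansion}. The result is
\begin{align}
[F,F_a]&\succeq F_a\otimes F_a+\frac12\iint(H_{a,b}-H_{a,c})\otimes(H_{a,b}-H_{a,c})
\,d\nu(b)\,d\nu(c)\notag\\
&=\int H_{a,b}\otimes H_{a,b}\,d\nu(b).\label{two-steps}
\end{align}
Write $H_{a,b}/F=\sum_{n\ge0}h_n(a,b)z^{-n-1}$ and $\varphi=\sum_n\varphi_nx^n$,
and put $h:=\sum_n\varphi_nh_n$. We divide \eqref{two-steps} by $F(z)F(w)$, apply
\eqref{hankel}, and integrate against $\mu$. This gives
$$\int\varphi^2\,d\rho\ge\iint h(a,b)^2\,d\mu(a)\,d\nu(b).$$
By Lemma \ref{expansion} and its version with $\mu$ and $\nu$ interchanged,
$$\int h(a,b)\,d\nu(b)=K_{\mu,\nu}\varphi(a),\qquad
\int h(a,b)\,d\mu(a)=K_{\nu,\mu}\varphi(b).$$
In particular, $h$ has mean $\int\varphi\,d\rho=0$. These two functions are
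therefore the projections of $h$ onto two orthogonal subspaces of
$L^2(\mu\otimes\nu)$, and Bessel's inequality completes the proof.
\end{proof}

For $\mu\in\cM$ and polynomials $\varphi$ we define
$$\ell_\mu(\varphi):=\int\varphi'\,d\mu
+\gamma\iint\frac{\varphi(x)-\varphi(y)}{x-y}\,d\mu(x)\,d\mu(y).$$
Let the Fisher information $\Phi_\gamma(\mu)\in\,]0,\infty]$ be the least
constant with
$\ell_\mu(\varphi)^2\le\Phi_\gamma(\mu)\int\varphi^2\,d\mu$ for all polynomials
$\varphi$. If $\mu$ has a smooth density $p$ with compact support, then
integration by parts gives
$$\Phi_\gamma(\mu)=\int\Bigl(-\frac{p'(x)}{p(x)}
+2\gamma\,\mathrm{p.v.}\!\int\frac{p(y)}{x-y}\,dy\Bigr)^2p(x)\,dx .$$
The two terms are the classical score and $\gamma$ times the free one.

\begin{corollary}\label{stam}
For all $\gamma>0$ and $\mu,\nu\in\cM$,
$$\frac1{\Phi_\gamma(\mu\gconv\nu)}\ge\frac1{\Phi_\gamma(\mu)}+\frac1{\Phi_\gamma(\nu)}.$$
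Equality holds for $\mu=\omega_r$ and $\nu=\omega_t$ with $r,t>0$.
\end{corollary}

\begin{proof}
We apply all functionals to the generating series $\psi_z(x):=1/(z-x)$ of the
monomials. With $G:=\partial f/f$ we have
$\ell_\mu(\psi_z)=-G'+\gamma G^2=f''/(\gamma f)$. Hence $\ell_\mu$ maps the
function $a\mapsto f^a$ to $f''/\gamma$. Put $\rho:=\mu\gconv\nu$. Since
$K_{\mu,\nu}\psi_z(a)=F_a/F$, we conclude from \eqref{commute} that
$$\ell_\mu(K_{\mu,\nu}\psi_z)=\frac{f''*_\gamma g}{\gamma F}=\frac{F''}{\gamma F}
=\ell_\rho(\psi_z).$$
Thus $\ell_\rho=\ell_\mu\circ K_{\mu,\nu}=\ell_\nu\circ K_{\nu,\mu}$. Let
$\lambda\in[0,1]$ and $\int\varphi\,d\rho=0$. The Cauchy--Schwarz inequality and
Theorem \ref{variance} give, with the convention $0\cdot\infty=0$,
\begin{align*}
\ell_\rho(\varphi)^2&=\bigl(\lambda\,\ell_\mu(K_{\mu,\nu}\varphi)
+(1-\lambda)\,\ell_\nu(K_{\nu,\mu}\varphi)\bigr)^2\\
&\le\bigl(\lambda^2\Phi_\gamma(\mu)+(1-\lambda)^2\Phi_\gamma(\nu)\bigr)
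\int\varphi^2\,d\rho,
\end{align*}
whenever the constant on the right is finite. As $\ell_\rho(1)=0$, this constant
is an upper bound for $\Phi_\gamma(\rho)$. Minimizing over $\lambda$ proves the
inequality.

Finally, \eqref{second-kind} shows that
$\int x\psi_z\,d\omega_t=t(\gamma+1)u_1^{(t)}/u_{-1}^{(t)}
=t\,\ell_{\omega_t}(\psi_z)$. Hence
$\ell_{\omega_t}(\varphi)=t^{-1}\int x\varphi\,d\omega_t$ and
$\Phi_\gamma(\omega_t)=(\gamma+1)/t$. Since $\omega_r\gconv\omega_t$ has the
moments of $\omega_{r+t}$, the last assertion follows.
\end{proof}

\section{The discrete case and Jack polynomials}

Let $\pi$ be a probability measure on $\Z$ with finite support. It describes the
frequencies of the parts of a long signature. We associate with it the set
$$I(\pi):=\bigcup_{j:\,\pi(\{j\})>0}
\bigl[\,j-\gamma\pi([j,\infty[),\ j-\gamma\pi(]j,\infty[)\,\bigr].$$
Call a finite union of nondegenerate compact intervals a \emph{$\gamma$-set} if
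its total length is $\gamma$, and if its maximum and the lengths of all its gaps
are integers. Then $\pi\mapsto I(\pi)$ is a bijection onto the $\gamma$-sets. For
a $\gamma$-set $I$ with components $[l_j,r_j]$ we put
$$f_I(z):=\prod_j\frac{\Gamma(z-r_j)}{\Gamma(z-l_j)},\qquad
e_\gamma(z):=f_{[-\gamma,0]}(z)=\frac{\Gamma(z)}{\Gamma(z+\gamma)}.$$
If $I\subset[m-\gamma,n]$ with integers $m\le n$, then $I$ arises from this
interval, up to finitely many points, by removing $n-m$ non-overlapping intervals
$[y-1,y]$. Each removal multiplies the function by $z-y$. Hence
\begin{equation}\label{form}
f_I(z)=\frac{\Gamma(z-n)}{\Gamma(z-m+\gamma)}\,R(z)
\end{equation}
with a monic polynomial $R$ of degree $n-m$. In particular, $f_I$ belongs to
$\cE_\gamma:=e_\gamma(z)\R[[1/z]]$ and has the leading term $e_\gamma$. Since
$e_{\gamma+1}=e_\gamma/(z+\gamma)$, we may define $B_\gamma$ and $*_\gamma$ on
$\cE_\gamma$ as in \eqref{def-B}, with $e_{\gamma+n}$ in place of $z^{-\gamma-n}$.

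The connection with Jack polynomials $P_\lambda$ is not needed in the proof
below, but it explains the problem. Let $\lambda\in\Z^N$ be a signature,
$k=\gamma/N$, and $\pi=\frac1N\sum_i\delta_{\lambda_i}$. Then, by \cite{OO},
\cite{C},
$$B_\gamma f_{I(\pi)}(s)=\frac{P_\lambda(x,1,\ldots,1)}{P_\lambda(1,\ldots,1)},
\qquad x=\frac1{1-s}.$$
Multiplying these functions amounts to adding the quantized $\gamma$-cumulants of
\cite{CD}. This describes the law of large numbers for products of Jack
polynomials at high temperature. Here the uniform distribution on $I(\pi)$ is the
limit of the empirical measures of the shifted parts $\lambda_i-k(i-1)$.
Positivity of the resulting moment sequence would follow from Stanley's
conjecture. The next theorem proves it unconditionally.

\begin{theorem}\label{discrete}
Let $\gamma>0$, and let $\pi_1,\pi_2$ be probability measures on $\Z$ with finite
support. Then there is a unique probability measure $\pi$ on $\Z$ with finite
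support such that
$$f_{I(\pi)}=f_{I(\pi_1)}*_\gamma f_{I(\pi_2)}.$$
\end{theorem}

\begin{proof}
We first derive the discrete versions of \eqref{rules} and \eqref{urn}, then
repeat the induction, and finally identify the product.

\emph{Step 1.} For $g\in\cE_\gamma$ put $\partial g(z):=(g(z)-g(z+1))/\gamma$,
and write $\zeta:=z+\gamma$. We have
$$e_{\gamma+n}(z)-e_{\gamma+n}(z+1)=(\gamma+n)e_{\gamma+n+1}(z),\qquad
\zeta e_{\gamma+n+1}=e_{\gamma+n}-n\,e_{\gamma+n+1}.$$
For $u\in\cE_{\gamma+1}$ and $U:=B_{\gamma+1}u$ it follows that
$$B_\gamma u=\frac s\gamma\,U,\qquad B_{\gamma+1}(\partial g)=B_\gamma g,\qquad
B_\gamma(\zeta u)=U+\frac s\gamma(1-s)U'.$$
In particular, $\partial(f*_\gamma g)=(\partial f)*_\gamma g$, and
$B_\gamma(g(\cdot-y))=(1-s)^{-y}B_\gamma g$ for $y\in\Z$. As $(1-s)\,d/ds$ is a
derivation, the proof of \eqref{step1} and \eqref{step2} remains valid with
$\zeta$ in place of $z$.

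For a $\gamma$-set $I$,
\begin{equation}\label{ratio}
\frac{f_I(z+1)}{f_I(z)}=\prod_j\frac{z-r_j}{z-l_j}
=\exp\Bigl(-\int_I\frac{dx}{z-x}\Bigr)=1-\gamma\int\frac{d\sigma_I(a)}{z-a}.
\end{equation}
Here $\sigma_I$ is a probability measure on the left endpoints $l_j$, because
zeros and poles interlace and $\sum_j(r_j-l_j)=\gamma$. Thus
$\partial f_I=\int f_I^a\,d\sigma_I(a)$. Moreover, if $a$ is a left endpoint of
$I$, then $I\cup[a-1,a]$ is a $(\gamma+1)$-set, and
\begin{equation}\label{closed}
f_I^a=f_{I\cup[a-1,a]}.
\end{equation}
All left endpoints of $I$ other than $a$ are left endpoints of this larger set.

\emph{Step 2.} Let $I,J$ be $\gamma$-sets, put $f:=f_I$ and $g:=f_J$, and use the
notation \eqref{notation}. Since
$\zeta\,\partial g-g=\int(b+\gamma)g^b\,d\sigma_J(b)$ and
$f=\zeta f^a-(a+\gamma)f^a$, Lemma \ref{expansion} takes the form
$$F_a=\int H_{a,b}\,d\sigma_J(b),\qquad
F=\int(z-\gamma-a-b)\,H_{a,b}\,d\sigma_J(b).$$
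The additional term $-\gamma F_a$ does not contribute to $[F,F_a]$. Hence
\eqref{rec} holds with $\sigma_J$ in place of $\nu$.

We form the matrices $M_n^\gamma$ with respect to the products
$e_{\gamma+1+i}(z)e_{\gamma+1+j}(w)$, so that \eqref{block} still holds. The
induction now runs over all $\gamma>0$, all $\gamma$-sets $I,J$, and all left
endpoints $a$ of $I$. Only pairs $b\ne c$ of left endpoints of $J$ contribute to
\eqref{rec}. For these pairs, by \eqref{closed}, the substitution \eqref{subst}
leads to the admissible data
$$\bigl(\gamma+1,\ J\cup[b-1,b],\ I\cup[a-1,a],\ c\bigr).$$
So all $M_n^\gamma([F,F_a])$ are positive semidefinite. By \eqref{hankel} and
$\partial F=\int F_a\,d\sigma_I(a)$, the coefficients of $\partial F/F$ are then
the moments of a probability measure $\sigma$.

\emph{Step 3.} Let $V_{m,n}$ be the space of the functions \eqref{form} with an
arbitrary real polynomial $R$ of degree at most $n-m$. It contains the functions
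$e_\gamma(z-y)$ for $y=m,\ldots,n$. Their images $(1-s)^{-y}$ under $B_\gamma$
are linearly independent, so they form a basis. It follows that
$V_{m,n}*_\gamma V_{m',n'}\subset V_{m+m',n+n'}$. Therefore $F$ has the form
\eqref{form} for suitable integers $m\le n$. The polynomial $R$ is monic of
degree $n-m$, because $B_\gamma F(0)=1$. We obtain
\begin{equation}\label{final}
1-\gamma\int\frac{d\sigma(x)}{z-x}=\frac{F(z+1)}{F(z)}
=\frac{z-n}{z-m+\gamma}\cdot\frac{R(z+1)}{R(z)}.
\end{equation}
This function is rational, so $\sigma$ has finite support. Its zeros and poles
are therefore real, simple and interlacing. Hence it equals
$\exp(-\int_A(z-x)^{-1}dx)$ for a finite union $A$ of nondegenerate compact
intervals of total length $\gamma$.

All zeros of $R$ are real. Otherwise a nonreal zero with maximal real part would
be a pole of \eqref{final}. Let $y_1,\ldots,y_{n-m}$ be these zeros. Taking
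logarithms in \eqref{final} and inverting the Cauchy transform, we find
$$\mathbf 1_A=\mathbf 1_{[m-\gamma,n]}-\sum_{j=1}^{n-m}\mathbf 1_{[y_j-1,y_j]}
\qquad\text{almost everywhere.}$$
So the intervals $[y_j-1,y_j]$ lie in $[m-\gamma,n]$ and do not overlap. Thus $A$
is a $\gamma$-set, and $F=f_A$ by \eqref{form}. This proves the existence of
$\pi$. Uniqueness follows from \eqref{ratio}.
\end{proof}

For example, let $\pi_1=\pi_2=\frac12(\delta_0+\delta_1)$. Then
$R(z)=(z-\frac{3-\gamma}2)^2-\frac{\gamma+1}4$, and $\pi$ is the measure on
$\{0,1,2\}$ with $\pi(\{0\})=\pi(\{2\})$ and
$$\pi(\{1\})=\frac1{1+\sqrt{1+\gamma}}.$$
For $\gamma\to0$ we recover the binomial distribution.

\end{document}
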